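# Hitting times for Latin squares, Steiner triple systems and 1-factorizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reveal the triangles of $K_{n,n,n}$ in random order. We prove that, with high probability, they contain a Latin square as soon as every edge lies in a revealed triangle. The same holds for Steiner triple systems, for 1-factorizations of complete graphs, and for all nearly complete divisible host graphs. In particular, the sharp threshold is $2\log n/n$. This proves conjectures of Sah, Sawhney and Simkin and of Kang, Kelly, Kühn, Methuku and Osthus.

## 1. Introduction

### Previous results

Keep each triangle of $K_{n,n,n}$, or of $K_n$ with $n\equiv1,3\pmod 6$, independently with probability $p$. When do the kept triangles contain a Latin square, or a Steiner triple system?

Sah, Sawhney and Simkin [18] showed that $p=n^{-1+o(1)}$ suffices. Kang, Kelly, Kühn, Methuku and Osthus [11] improved this to $C\log^2n/n$. They also treated 1-factorizations of complete graphs and, in their main theorem, of $d$-regular subgraphs of $K_{n,n}$ with $d\ge(1-\alpha)n$. The best bound known to us is $C\log n/n$ with a large constant $C$, due independently to Keevash [12] and to Jain and Pham [8]. Keevash's theorem also covers dense quasirandom regular bipartite graphs, which we do not consider.

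Every edge must lie in a kept triangle, which requires $p\ge(2-o(1))\log n/n$. It was conjectured in [18] for Steiner triple systems, and in [11, §1.4] for Latin squares and 1-factorizations, that this is the only obstruction, even in the hitting time sense. We prove these conjectures. The analogue for hypergraph perfect matchings is a theorem of Kahn [9], proved by different methods.

### New results

Let $V_1,V_2,V_3$ be finite sets in one of three configurations:

- **(L)** they are pairwise disjoint;
- **(F)** $V_1=V_2$, and $V_3$ is disjoint from this set;
- **(S)** $V_1=V_2=V_3$.

A *triangle* always means a set of three distinct vertices $v_1,v_2,v_3$ with $v_i\in V_i$. Let $K$ be the graph of all pairs that lie in triangles. We identify graphs with their edge sets. A *packing* is a set of edge-disjoint triangles, and a *decomposition* of $G\subseteq K$ is a packing whose edges are exactly those of $G$. With suitable class sizes, decompositions of $K$ are Latin squares, 1-factorizations with colour set $V_3$, and Steiner triple systems, respectively.

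We call $G$ *divisible* if it satisfies the obvious necessary conditions:

- in (L), each vertex has equally many neighbours in the other two classes;
- in (F), each vertex of $V_1$ has equally many neighbours in $V_1$ and $V_3$, and each vertex of $V_3$ has even degree;
- in (S), all degrees are even and $3$ divides $|G|$.

Deleting the edges of a packing preserves divisibility. We call $G$ *$\alpha$-dense* if $(1-\alpha)n\le|V_i|\le n$ for all $i$ and $\Delta(K-G)\le\alpha n$. "Whp" means with probability $1-o(1)$ as $n\to\infty$, uniformly over the objects in the statement.

**Theorem 1.** *There is an absolute constant $\alpha>0$ such that the following holds. Let $G$ be divisible and $\alpha$-dense, and reveal its triangles in uniformly random order. Whp, at the first moment when every edge of $G$ lies in a revealed triangle, the revealed triangles contain a decomposition of $G$.*

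**Corollary 2.** *Let $G$ be as in Theorem 1, with each edge in exactly $D$ triangles of $G$. Fix $x\in\mathbb R$ and keep each triangle of $G$ independently with probability $(\log|G|+x)/D$. The probability that the kept triangles contain a decomposition tends to $\exp(-\mathrm e^{-x})$.*

This covers the graphs in the main theorem of [11], where $D=d$ and $|G|=3nd$. For $p=(2\log n+x)/n$ it gives the following limits.

| Structure | Limiting probability |
|---|---|
| Latin square of order $n$ | $\exp(-3\mathrm e^{-x})$ |
| 1-factorization of $K_n$, $n$ even | $\exp(-\frac32\mathrm e^{-x})$ |
| Steiner triple system, $n\equiv1,3\pmod6$ | $\exp(-\frac12\mathrm e^{-x})$ |

We also obtain the optimal constant in a conjecture of Casselgren and Häggkvist [3].

**Corollary 3.** *Fix $\varepsilon>0$. Give the edges of $K_{n,n}$ independent uniformly random $k$-subsets of $[n]$ as lists. Whp a proper edge-colouring from the lists exists if $k\ge(2+\varepsilon)\log n$, and does not exist if $k\le(2-\varepsilon)\log n$.*

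Most of the work goes into the following theorem, in which $\eta$ may be arbitrarily small.

**Theorem 4.** *For every $\eta>0$ there is $\alpha>0$ such that the following holds. Let $G$ be divisible and $\alpha$-dense. Let every edge of $G$ choose $\lceil\eta\log n\rceil$ triangles of $G$ containing it, uniformly and independently. Whp the chosen triangles contain a decomposition of $G$.*

### Method

The theorem of Frankston, Kahn, Narayanan and Park [6] turns an $O(1/n)$-spread random decomposition into the bound $C\log n/n$. No random decomposition is $o(1/n)$-spread, because each edge must be covered by one of at most $n$ triangles.

We therefore first expose some of the random triangles and use them to cover all edges whose location is predictable. Conditionally on this exposure, the remaining task sits on a random set of edges that contains any given edge with small probability. Fragmentation then completes the task with an arbitrarily small constant. We use this idea twice: for the bulk of the graph in Section 5, and for an absorber in Section 7.

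The overall scheme is refined absorption, due to Delcourt and Postle [5], with spread boosters as in Delcourt, Kelly and Postle [4]. Other borrowed ideas are credited where they appear. Apart from textbook facts, the only result used without proof is the routing property of the Beneš network, stated in Section 6.

## 2. Preliminaries

Throughout, put
$$c=10^{-5},\qquad q=8/n.$$
Logarithms are natural, $n$ is large, and we omit immaterial roundings. We write $a\ll b$ if the constant $a$ is chosen sufficiently small in terms of $b$. For a triangle $T$ or a packing $P$, its edge set is $\partial T$ or $\partial P$. For a real function $w$ on triangles, put $\partial w(e)=\sum_{T\supset e}w(T)$.

In an *$\eta$-sample*, each edge of $K$ has a list of $\eta\log n$ independent uniformly random triangles of $K$ containing it. It suffices to prove Theorem 4 for an $\eta$-sample. Indeed, for $e\in G$ we may replace each entry that is not a triangle of $G$ by a fresh uniform triangle of $G$ containing $e$. By splitting the lists, we can split a sample into independent smaller samples.

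**Lemma 5.** *If $\gamma\ll\eta$, an $\eta$-sample can be coupled so that whp it contains a binomial random set of triangles of density $\gamma\log n/n$.*

*Proof.* Put $p=\gamma\log n/n$. An edge lying in $N\le n$ triangles takes the first $\mathrm{Poisson}(pN)$ entries of an infinite extension of its list. Each triangle is then taken independently with probability $1-\mathrm e^{-3p}\ge p$. An edge overruns its list with probability at most $(\mathrm e\gamma/\eta)^{\eta\log n}\le n^{-3}$. ∎

The next lemma uses the minimal fragments of Park and Pham [17]. That stronger spread conditions allow fewer fragmentation rounds goes back to Kahn, Narayanan and Park [10].

**Lemma 6.** *Let $\varepsilon\ll\eta$. Let $\mu$ be a measure on packings, of total mass between $1/2$ and $1$. Suppose that every subset $P$ of a member of its support satisfies*
$$\int(1+1/q)^{|P\cap F|}\,d\mu(F)=\sum_{S\subseteq P}q^{-|S|}\mu\{F:F\supseteq S\}\le\mathrm e^{\varepsilon|P|}.\tag{1}$$
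*Then whp an $\eta$-sample contains a member of the support of $\mu$.*

*Proof.* We first describe one round. Suppose all members of the support have size at most $\ell$. Let $W$ be a binomial set of triangles of density $\lambda q$, where $\lambda\ge1$. For $F$ in the support, let $U(F,W)\subseteq F$ be a smallest set of the form $F'\setminus W$, with $F'\subseteq F\cup W$ in the support.

For each set $Z$ containing a member of the support, fix one such member $\chi(Z)$. If $U=U(F,W)$ and $Z=W\cup U$, then $\chi(Z)\setminus W\subseteq U$, so minimality gives $U\subseteq\chi(Z)$. Also $\mathbb P(W=Z\setminus U)\le(\lambda q)^{-|U|}\mathbb P(W=Z)$. Hence
$$\mathbb E\,\mu\{F:|U(F,W)|\ge m\}\le\sum_Z\mathbb P(W=Z)\sum_{\substack{U\subseteq\chi(Z)\\|U|\ge m}}(\lambda q)^{-|U|}\mu\{F\supseteq U\}\le\lambda^{-m}\mathrm e^{\varepsilon\ell}.$$
Push $\mu$ forward under $F\mapsto U(F,W)$ and discard the sets of size at least $m$. The new measure still satisfies (1). Each member of its support, together with $W$, contains a member of the old support.

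Start with $\ell=n^3$. While $\ell>\log\log n$, perform a round with a fresh $W$, with $\lambda=\mathrm e$ and $m=2\varepsilon\ell$, and replace $\ell$ by $2\varepsilon\ell$. The expected losses of mass are at most $\mathrm e^{-\varepsilon\ell}$, and these sum to $o(1)$. Then perform one round with $\lambda=\sqrt{\log n}$ and $m=1$. Its expected loss is at most $(\log n)^{\varepsilon-1/2}$.

Whp some mass survives, necessarily on the empty set. The union of the sets $W$ then contains a member of the original support. This union is binomial of density at most $9q\log n/\log(1/(2\varepsilon))$, so Lemma 5 applies. ∎

**Greedy covering.** We use the following procedure several times. Let $Y\subseteq K$ have $\Delta(Y)\le\beta n$, where $1/n\le\beta\le1$. For each $e\in Y$ in turn, choose a triangle $e\cup\{x\}$ whose other two edges lie outside $Y$, and call $x$ its *apex*. A triangle is *blocked* if it shares an edge with an earlier choice, or if its apex has already been an apex at least $\sqrt\beta n$ times. As long as we choose only unblocked triangles:

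**(G)** *The union of the chosen triangles has maximum degree at most $5\sqrt\beta n$. At most $12\sqrt\beta n$ triangles on the current edge are blocked.*

Indeed, each vertex is in at most $\beta n+\sqrt\beta n+1$ chosen triangles, and at most $|Y|/(\sqrt\beta n)\le\frac32\sqrt\beta n$ vertices reach the apex limit.

An *$X$-triangle on $e$* is a triangle containing $e$ whose other two edges lie in $X$. A *reserve* is a divisible graph $X$ with $\Delta(X)\le n^{1-c}$ such that there are at least $n^{1-7c}$ $X$-triangles on every edge of $K$.

**Lemma 7.** *Every $0.01$-dense graph $G$ contains a reserve.*

*Proof.* Put each edge of $G$ in $Y$ independently with probability $n^{-3c}$. By Chernoff's bound, whp $\Delta(Y)\le3n^{1-3c}$ and there are at least $n^{1-7c}$ $Y$-triangles on every edge of $K$. Cover $Y$ greedily by triangles of $G$, which is possible by (G), and let $X$ be their union. ∎

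## 3. The random greedy packing is spread

Let $J\subseteq K$, and let $w\ge0$ be a function on the triangles of $J$. Each triangle $T$ *rings* at the points of an independent Poisson process whose intensity at time $s$ is $w(T)\mathrm e^{2s}$. A ringing triangle is *accepted* if its three edges are still uncovered. Let $M_s$ be the packing accepted by time $s$, and put $J_s=J-\partial M_s$.

**Lemma 8.** *There is an absolute constant $C_0$ with the following property. Suppose that $w\le n^{-0.9}$ and $|\partial w-1|\le\delta$ on $J$, where $\delta\ge n^{-0.1}$. Let $t\ge0$ satisfy $\delta\mathrm e^{10t}\le1/200$. Then there is an event $\mathcal G$, holding whp, on which $\Delta(J_t)\le6\mathrm e^{-t/4}n$. Moreover, for every packing $S$ and every $E\subseteq J$,*
$$\mathbb P(\mathcal G,\ S\subseteq M_t,\ E\subseteq J_t)\le(C_0\mathrm e^{-0.9t})^{|E|}\prod_{T\in S}C_0w(T).\tag{2}$$

*Proof.* Since $\mathrm e^t\le n^{0.01}$, all intensities up to time $t$ are at most $\xi=n^{-0.8}$. We use the following standard fact. For a counting process with bounded intensity $r(s)$,
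$$\mathbb P\Big(\text{no jump occurs and }\int r(s)\,ds\ge I\Big)\le\mathrm e^{-I}.\tag{3}$$
It holds because $\mathbf 1[\text{no jump by time }s]\exp(\int_0^sr)$ is a martingale.

*Step 1: covering rates.* For $e\in J$, put
$$D_e(s)=\mathrm e^{2s}\sum_{T\supset e}w(T)\,\mathbf 1[\partial T-e\subseteq J_s].$$
If $e\in J_s$, this is the rate at which $e$ is covered. Let $\delta_s=2\delta\mathrm e^{10s}\le0.01$. Let $\theta$ be the first time at which $|D_e(s)-1|\ge\delta_s$ for some $e$.

Before $\theta$, an uncovered pair $\partial T-e=\{e',e''\}$ is destroyed at rate $D_{e'}+D_{e''}\pm\xi=2\pm3\delta_s$. So the drift of $D_e$ has absolute value at most $4\delta_s$. Two edges lie in at most one triangle, so the jumps of $D_e$ have size at most $3\xi$. The sum over possible jumps of rate times size is at most $3$.

Put $\lambda=\sqrt n$. Using $\mathrm e^x\le1+x+x^2$ for $|x|\le1$, the drift of $\exp(\lambda(\pm(D_e-1)-\delta_s))$, divided by its value, is at most
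$$4\lambda\delta_s-10\lambda\delta_s+9\lambda^2\xi\le0.$$
These processes, stopped at $\theta$, are therefore supermartingales with initial value at most $\mathrm e^{-\lambda\delta}$. Hence $\mathbb P(\theta\le t)=O(n^2\mathrm e^{-\lambda\delta})=o(1)$.

*Step 2: a crude survival bound.* Before $\theta$, a set $E\subseteq J_s$ is hit at rate at least $0.99|E|/3$. Fix $s\le s'\le t$, condition on the history up to $s$, and put $\pi=\mathrm e^{-(s'-s)/4}$. By (3),
$$\mathbb P(\theta>s',\ E\subseteq J_{s'})\le\pi^{|E|}.$$
Give the edges of $J_s$ weights $a_e\in[0,a]$ with sum at most $\Sigma$. Expanding the product and using the last bound,
$$\mathbb E\Big[\mathbf 1_{\theta>s'}\prod_{e\in J_{s'}}\mathrm e^{a_e/a}\Big]\le\prod_{e\in J_s}\big(1+\pi(\mathrm e^{a_e/a}-1)\big)\le\mathrm e^{2\pi\Sigma/a}.$$
Thus
$$\mathbb P\Big(\theta>s',\ \sum_{e\in J_{s'}}a_e>3\pi\Sigma\Big)\le\mathrm e^{-\pi\Sigma/a}.\tag{4}$$

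We apply (4) in two ways. First take $s=0$, $s'=t$, unit weights on the edges at one vertex, and $\Sigma=2n$. This gives the asserted degree bound.

Second, take an integer $i$ with $0\le i\le t-40$ and an edge $e\in J$, and let $s=i$, $s'=i+40$. For each triangle $T\supset e$ of $J_i$, give weight $\mathrm e^{2i}w(T)$ to its other two edges. Here $a=\xi$ and $\Sigma=3$. So the weight remaining in $J_{i+40}$ is at most $9\mathrm e^{-10}$.

Let $\mathcal G$ be the event that $\theta>t$ and all these conclusions hold. By a union bound it holds whp.

*Step 3: a sharper rate.* Suppose that $\mathcal G$ holds, $s+40\le t$ and $E'\subseteq J_{s+40}$. Apply the last conclusion with $i=\lfloor s\rfloor$. For each $e\in E'$, the triangles of $J_s$ containing $e$ and another edge of $E'$ have total intensity at most $9\mathrm e^{-8}<0.01$. Counting only the triangles with exactly one edge in $E'$, we find that
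$$\text{at time }s,\text{ the set }E'\text{ is hit at rate at least }0.9|E'|.\tag{5}$$

*Step 4: proof of (2).* Write $S=\{T_1,\dots,T_r\}$. We may assume that $E\cap\partial S=\varnothing$. By the Mecke formula for Poisson processes, the probability in (2) is
$$\int_{[0,t]^r}p(t_1,\dots,t_r)\prod_jw(T_j)\mathrm e^{2t_j}\,dt_j.$$
Here $p$ refers to the process with an extra ring of each $T_j$ at time $t_j$. It is the probability that all the extra rings are accepted, $\mathcal G$ holds and $E\subseteq J_t$.

Give the edges of $T_j$ the deadline $t_j$, and those of $E$ the deadline $t$. Let $E'(s)$ be the set of edges with deadline greater than $s+40$. On the event defining $p$, we have $E'(s)\subseteq J_{s+40}$ for all $s\le t-40$. So (5) applies to $E'(s)$, yet at no time $s$ is $E'(s)$ hit. By (3),
$$p\le\exp\Big(-0.9\int_0^t|E'(s)|\,ds\Big)\le\mathrm e^{-0.9(t-40)|E|}\prod_j\mathrm e^{-2.7(t_j-40)}.$$
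Since $\int_0^\infty\mathrm e^{-0.7s}\,ds$ is finite, (2) follows. ∎

## 4. Fractional decompositions

Call $R\subseteq K$ *$(\rho,\delta)$-typical* if, for every $i$, every set $U\subseteq\bigcup_{j\ne i}V_j$ with $0\le|U|\le4$ has $(\rho^{|U|}\pm\delta)n$ common neighbours in $V_i$.

Fix a labelling $T=v_1v_2v_3$, with $v_i\in V_i$, of each triangle. Three further distinct vertices $x_i\in V_i$ define an *octahedron on $T$*. This is the set $O$ of the nine edges $v_ix_j$ and $x_ix_j$ with $i\ne j$. Its *near faces* are $x_1v_2v_3$, $v_1x_2v_3$, $v_1v_2x_3$. Its *far faces* are $v_1x_2x_3$, $x_1v_2x_3$, $x_1x_2v_3$. Its *opposite face* is $x_1x_2x_3$. Note that:

**(O)** *The far faces decompose $O$. The near faces and the opposite face decompose $O\cup\partial T$.*

The next lemma is a form of the regularity boosting of Glock, Kühn, Lo and Osthus [7].

**Lemma 9.** *Let $\delta\ll\rho\le1$. If $R$ is divisible and $(\rho,\delta)$-typical, there is a function $w$ on its triangles with $0\le w\le2/(\rho^2n)$ and $\partial w=1$ on $R$.*

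*Proof.* Implicit constants may depend on $\rho$, and norms are maximum norms. Call $f:K\to\mathbb R$ *balanced* if it satisfies the weighted versions of the "equally many neighbours" conditions in the definition of divisibility. In case (S) there is no condition. The indicator $\mathbf 1_R$ and all functions $\partial w$ are balanced.

We claim that if $f$ is balanced and supported on $R$, with $\|f\|\le1$, then some $w'$ supported on the triangles of $R$ satisfies
$$\|w'\|=O(1/n),\qquad\|f-\partial w'\|\le1/2.\tag{6}$$
Granting this, iteration and a geometric series give an exact solution of $\partial w'=f$ with $\|w'\|=O(\|f\|/n)$. Let $w^*$ equal $1/(\rho^2n)$ on the triangles of $R$. Apply this to $f=\mathbf 1_R-\partial w^*$, which has norm $O(\delta)$. Then $w=w^*+w'$ proves the lemma.

To prove (6), we first work in $K$. Put $f(v)=\frac12\sum_{e\ni v}f(e)$ and $f(\varnothing)=\frac13\sum_ef(e)$. Let $N(U)$ be the number of triangles of $K$ containing $U$. Define
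$$w_0(T)=\sum_{e\in\partial T}\frac{f(e)}{N(e)}-\sum_{v\in T}\frac{f(v)}{N(v)}+\frac{f(\varnothing)}{N(\varnothing)}=O(1/n).$$
Fix $uv\in K$ and sum over the triangles $uvx$.

- The terms $f(uv)/N(uv)$ sum to $f(uv)$.
- Both $\sum_xf(ux)/N(ux)$ and $\sum_xf(u)/N(u)$ equal $\kappa f(u)/n+O(\delta)$. Here $\kappa=2$ if $v$ and $x$ lie in the same class. Otherwise $\kappa=1$, using balance. So these sums cancel up to $O(\delta)$, and likewise with $u$ and $v$ exchanged.
- Suppose each triangle has $\kappa'$ vertices in the class of $x$. Over this class, $f(x)$ sums to $\kappa'f(\varnothing)$ by balance, while $N(x)$ is constant and sums to $\kappa'N(\varnothing)$. So the remaining terms cancel up to $O(1/n)$.

Thus $\|\partial w_0-f\|=O(\delta)$.

For each triangle $T$ of $K$, choose a uniformly random octahedron $O\subseteq R$ on $T$. Replace the weight $w_0(T)$ on $T$ by weight $w_0(T)$ on each near face and on the opposite face, and $-w_0(T)$ on each far face. Let $w_1$ be the expected result. By (O), $\partial w_1=\partial w_0$.

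By typicality, each $T$ has $(1+O(\delta))\rho^9n^3$ such octahedra. A given triangle can be a face with $j$ new vertices for $O(n^j)$ triangles $T$, each time with probability $O(n^{-j})$. Hence $\|w_1\|=O(1/n)$.

Suppose a triangle $T'$ with an edge $e\notin R$ receives weight. Then $T'$ is an $R$-triangle on $e$, and it occurs only as a near face for triangles $T\supset e$ with $T\ne T'$. For each such $T$ it occurs with probability $(1+O(\delta))/(\rho^2n)$, by typicality. Since $f(e)=0$,
$$w_1(T')=\frac{\partial w_0(e)+O(\delta)}{\rho^2n}=O(\delta/n).$$
So the restriction $w'$ of $w_1$ to the triangles of $R$ has $\|f-\partial w'\|=O(\delta)$. This proves (6). ∎

## 5. Covering everything outside a reserve

We ignore isolated vertices when calling a graph connected.

**Proposition 10.** *Let $\alpha\ll\eta$. Let $G$ be divisible and $\alpha$-dense, and let $X\subseteq G$ be a reserve. Whp an $\eta$-sample contains a packing $P$ of triangles of $G$ such that $G-\partial P$ is a connected subgraph of $X$.*

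*Proof.* Choose $\alpha\ll\beta\ll\rho\ll\eta$. Split the sample into four independent samples $H_1,\dots,H_4$, with lists of length $k=\eta\log n/4$. Let $J=G-X$, which is divisible. Independently of the samples, put each edge of $J$ in $R$ independently with probability $\rho$. Whp $R$ is $(\rho,6\alpha)$-typical and $J-R$ is $(1-\rho,6\alpha)$-typical.

*Step 1: bad edges.* For each $e\in J-R$, reveal only which positions of its $H_1$-list hold $R$-triangles on $e$. Call $e$ *bad* if there are fewer than $\rho^2k/2$ of them. Given a typical $R$, edges are bad independently, each with probability $o(1)$. So whp the bad edges form a graph of maximum degree $o(n)$.

Cover this graph greedily by triangles of $J-R$, always taking the first permissible entry of the $H_2$-list. By typicality and (G), each entry is unusable with probability at most $3\rho$. Since $(3\rho)^k\le n^{-3}$, this succeeds whp.

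*Step 2: most edges.* Run the process of Section 3 on what remains of $J-R$. Use the constant weight $w=1/((1-\rho)^2n)$, and stop at the constant time $t$ given by $6\mathrm e^{-t/4}=\beta$. Lemma 8 applies with $\delta=10\alpha$. Whp the uncovered graph $Y$ has $\Delta(Y)\le\beta n$.

We draw the rings for this step in advance, for all triangles of $K$, independently of $R,H_1,H_2,H_4$. The triangles that ring form a binomial set of density $O(1/n)$. By Lemma 5 we may assume that whp they all belong to $H_3$.

*Step 3: the rest of $J-R$.* Cover $Y$ greedily by $R$-triangles, always taking the first unblocked one in the $H_1$-list. No edge of $Y$ is bad. So each has at least $\rho^2k/2$ entries that are still independent and uniform among the $R$-triangles on it. By (G), each is blocked with probability at most $14\sqrt\beta/\rho^2$. Since $\beta\ll\rho$, all are blocked with probability at most $n^{-3}$. So this step succeeds whp.

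The uncovered part $R'$ of $J$ is now a divisible, $(\rho,6\alpha+20\sqrt\beta)$-typical subgraph of $R$.

*Step 4: a provisional completion.* This step uses fresh randomness and ignores the samples. Take $w$ from Lemma 9 for $R'$. Apply Lemma 8 with $\delta=n^{-0.1}$ and $t=\log n/200$. On its event $\mathcal G$, the uncovered graph $Y'\subseteq R'$ has maximum degree at most $6n^{1-1/800}$.

Cover $Y'$ greedily, choosing uniformly among the unblocked $X$-triangles. By (G), only $O(n^{1-1/1600})=o(n^{1-7c})$ triangles are blocked, so there are always at least $n^{1-7c}/2$ choices. By (G) again, the ends of every edge of $K$ still have a common neighbour in the unused part of $X$. That part is therefore connected. Let $F$ be the set of all triangles chosen in Step 4.

*Step 5: finding a completion in $H_4$.* Let $\mathcal E$ be the event that Steps 1–4 succeed, including the event $\mathcal G$ of Step 4. Let $\omega$ consist of $H_1$, $H_2$ and the rings of Step 2. By Markov's inequality, whp $\mathbb P(\mathcal E\mid\omega)\ge1/2$. Fix such an $\omega$, and put $\mu(\cdot)=\mathbb P(\mathcal E,\ F\in\cdot\mid\omega)$.

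Given $\omega$, the graph $R$ is still a binomial random subgraph of $J$. Let $S$ be a subset of a possible $F$. Write $S=S_1\cup S_2$, where the triangles of $S_1$ lie in $J$ and those of $S_2$ have two edges in $X$. For $S\subseteq F$ we first need $\partial S_1\subseteq R$, which has probability $\rho^{3|S_1|}$. Given $R$, apply (2) to $S_1$ and $E=J\cap\partial S_2$, and then use the uniform choices in Step 4. This gives
$$\mu\{F\supseteq S\}\le\Big(\rho^3\cdot\frac{2C_0}{\rho^2n}\Big)^{|S_1|}\Big(C_0n^{-0.0045}\cdot2n^{7c-1}\Big)^{|S_2|}\le\Big(\frac{2C_0\rho}{n}\Big)^{|S|}.$$
So (1) holds with $\varepsilon=C_0\rho$. By Lemma 6, whp $H_4$ contains some $F$ in the support of $\mu$. Take a value of $R$ that can produce this $F$, and add the triangles that Steps 1–3 choose for this $R$ and $\omega$. The result is the required packing. ∎

## 6. An absorber

The next proposition is deterministic. It gives a refined omni-absorber in the sense of Delcourt and Postle [5], who constructed these for complete hosts. A Latin square version appears in Lesgourgues and Postle [15]. We give a direct construction that handles all three cases.

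**Proposition 11.** *Let $G$ be $0.01$-dense, and let $X\subseteq G$ have $\Delta(X)\le\Delta:=\lceil n^{1-c}\rceil$. There are a graph $A\subseteq G-X$ and a family $\mathcal F$ of triangles of $A\cup X$ such that:*

1. *$A$ has maximum degree $O(\Delta\log^3n)$;*
2. *every edge lies in at most six members of $\mathcal F$;*
3. *if $L\subseteq X$ is empty, or is connected and divisible, then $\mathcal F$ contains a decomposition of $A\cup L$.*

We need two facts about the cube $Q_r=\{0,1\}^r$.

The *Beneš network* has nodes $Q_r\times\{0,\dots,2r\}$. It has arcs from $(x,j-1)$ to $(x,j)$ and to $(x',j)$, where $x'$ is $x$ with coordinate $\min(j,2r+1-j)$ flipped. The nodes at level $0$ are *inputs*, and those at level $2r$ are *outputs*.

**Fact** (Beneš [2]; see [14, §3.2]). *For every permutation $\pi$ of $Q_r$ there are node-disjoint directed paths from $(x,0)$ to $(\pi(x),2r)$, one for each $x\in Q_r$.*

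A *circulation* on the cube is an antisymmetric function on its oriented edges with zero net outflow at every vertex. A *square* is a unit flow around a two-dimensional face, with one orientation fixed for each face.

**Lemma 12.** *An integer circulation $f$ on $Q_d$ is an integer combination of squares with coefficients of absolute value at most $\|f\|_\infty+d^2$.*

*Proof.* We first show by induction that a real circulation is a real combination of squares with coefficients bounded by $\|f\|_\infty$. For $d\le1$ we have $f=0$. Otherwise, let $f_0,f_1$ be the restrictions of $f$ to two opposite facets. Subtracting the squares that join the facets, with coefficients $\pm(f_0-f_1)/2$, makes both restrictions equal to $(f_0+f_1)/2$. Conservation at the two ends of an edge between the facets now forces its flow to vanish. So both restrictions are circulations, and induction applies.

For integer $f$, round these coefficients to the nearest integers. Each edge lies in $d-1$ squares, so the remainder is an integer circulation of norm at most $(d-1)/2$. Clear one facet using the joining squares, with integer coefficients at most $d/2$ in absolute value. What is left is a circulation on the other facet, of norm at most $d-1$. By a second induction, all coefficients are bounded by
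$$\|f\|_\infty+d/2+(d-1)+(d-1)^2\le\|f\|_\infty+d^2.\qquad∎$$

*Proof of Proposition 11.*

*Step 1: lifting.* Let $\tilde V=\{(v,i):v\in V_i\}$, and call $i\in\mathbb Z_3$ the *type* of $(v,i)$. Let $\tilde X$ be the digraph on $\tilde V$ of all arcs $(u,i)\to(v,i+1)$ with $uv\in X$. At most six arcs lie above each edge. In- and out-degrees are at most $\Delta$.

Every $L$ as in (3) splits into closed trails that visit $V_1,V_2,V_3$ cyclically:

- In (L), orient edges from $V_i$ to $V_{i+1}$ and split into directed cycles.
- In (S), take an Euler tour. Its length is divisible by $3$.
- In (F), at each vertex of $V_1$ pair the edges to $V_1$ with the edges to $V_3$. At each vertex of $V_3$ pair the edges arbitrarily. Follow the pairings.

So there is $\tilde L\subseteq\tilde X$, consisting of exactly one arc above each edge of $L$, in which every vertex has equal in- and out-degree.

Let $d$ be minimal with $2^d\ge|\tilde V|$, and identify $\tilde V$ with a subset of $Q=Q_d$. Regard the other points of $Q$ as copies of distinct points of $\tilde V$, isolated in $\tilde X$. Every point $y\in Q$ then has a type $i$ and an image $\phi(y)\in V_i$, and each vertex is the image of at most six points.

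*Step 2: absorbing with short closed trails.* We construct a multidigraph $B$ on $Q$ and a family $\mathcal C$ of closed directed trails in $\tilde X\cup B$. They will have the property that every $\tilde L\cup B$ splits into members of $\mathcal C$.

By König's theorem, $\tilde X$ splits into $\Delta$ partial permutations. Route their inverses through the Beneš network and project to $Q$. This gives, for each $a\in\tilde X$, a walk of length at most $2d$ from the head of $a$ to its tail. In total, each cube edge is traversed at most $4\Delta$ times. Now add arcs to $B$ as follows, always using new parallel copies.

- For each $a$, add a trail $W_a$ along its walk, and also the reverse of $W_a$. Put $a+W_a$ in $\mathcal C$.
- For each two-dimensional face and each of its two orientations, add $4\Delta+d^2$ directed 4-cycles around it. Put them in $\mathcal C$.

Given $\tilde L$, use the trails $a+W_a$ with $a\in\tilde L$. These $W_a$ sum to a circulation of norm at most $4\Delta$. By Lemma 12, we can cancel it by using some of the 4-cycles. On each cube edge, equally many arcs then remain unused in the two directions.

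We pair off these arcs with a bounded-degree template, in the spirit of Montgomery [16]. Suppose the cube edge $xy$ carries $j$ arcs in each direction in total, so that $j=O(\Delta\log n)$. Take a Beneš network with $j\le2^r<2j$, and keep only $j$ inputs and $j$ outputs. Label the arcs $x\to y$ as $\nu^+$, for inputs $\nu$, and the arcs $y\to x$ as $\nu^-$, for outputs $\nu$. For every internal node $\nu$, add to $B$ new arcs $\nu^+$ from $x$ to $y$ and $\nu^-$ from $y$ to $x$. Put in $\mathcal C$ the 2-cycles $\{\nu^+,\nu^-\}$ for internal nodes $\nu$, and $\{\nu_1^+,\nu_2^-\}$ for network arcs $\nu_1\to\nu_2$.

Link the inputs of the unused arcs to the outputs of the unused arcs by disjoint paths. Use the 2-cycles of the arcs on these paths, and those of the internal nodes off these paths. This completes the splitting of $\tilde L\cup B$.

The degrees of $B$ are $O(\Delta\log^3n)$, and the trails in $\mathcal C$ have length $O(\log n)$. Each arc of $B$ lies in at most three of the trails, and each arc of $\tilde X$ in one.

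*Step 3: from trails to triangles.* Subdivide each arc of $B$ into a path of length 3, 4 or 5, with new vertices typed so that the type increases by one along every arc. Each member of $\mathcal C$ becomes a closed trail $h_0h_1\dots h_{3\ell-1}$, with $\ell\ge2$ and $h_i$ of type $i$.

For each such trail we add a gadget, modelled on the transformers of [1]. It has new vertices $z_0,\dots,z_{3\ell-1}$, with $z_i$ of type $i+2$ and indices taken modulo $3\ell$. Its edges are those of the edge-disjoint triangles
$$z_ih_{i+1}z_{i+1}\ \ (0\le i<3\ell),\qquad z_0z_{3i-1}z_{3i+1}\ \ (1\le i<\ell).\tag{7}$$
The gadget together with its trail is decomposed by
$$h_ih_{i+1}z_i\ \ (0\le i<3\ell),\qquad z_{3i-1}z_{3i}z_{3i+1}\ \ (1\le i<\ell),\qquad z_0z_{3i+1}z_{3i+2}\ \ (0\le i<\ell).\tag{8}$$
Each of these triangles has one vertex of each type.

Let $A^*$ be the simple graph formed by the subdivided $B$ and all gadgets. We decompose $A^*\cup\tilde L$ by taking (8) for the trails used in Step 2, and (7) for the others.

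*Step 4: embedding.* For some $\Delta'=O(\Delta\log^3n)$, the graph $A^*$ has at most $n\Delta'$ edges and maximum degree at most $\Delta'$. The set $Q$ is independent in $A^*$, and all other vertices have degree $O(\log n)$.

Extend $\phi$ one vertex at a time, first to the subdividing vertices and then to each gadget in the order $z_0,z_1,\dots$. Each new vertex $y$ has at most five earlier neighbours. The *load* of a vertex of $K$ is the sum of the $A^*$-degrees of its current preimages. If $y$ has type $i$, choose $\phi(y)\in V_i$ so that:

- it is joined to the images of the earlier neighbours of $y$ by unused edges of $G-X$;
- it differs from the image of every earlier vertex that shares with $y$ a neighbour outside $Q$;
- its load is at most $20\Delta'$.

All loads stay $O(\Delta')$. So the three conditions exclude at most $0.05n+o(n)$, $O(\log^2n)$ and $0.1n$ vertices respectively, and a choice exists.

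The earlier neighbours of $y$ have distinct images. This follows from the second condition, unless two of them lie in $Q$, in which case they are the ends of an arc of $\tilde X$. Hence $\phi$ maps the edges of $A^*$ injectively into $G-X$.

Let $A$ be the image of $A^*$, and let $\mathcal F$ consist of the images of all triangles in (7) and (8). An edge of $A$ lies in at most three members of $\mathcal F$, and an edge of $X$ in at most six. Properties 1–3 follow. ∎

## 7. Proof of Theorem 4

Choose $\alpha\ll1/m\ll\varepsilon\ll\eta$, with $m$ an integer. Split the sample into three independent samples $H_1,H_2,H_3$, with lists of length $k=\eta\log n/3$. Fix a reserve $X\subseteq G$ by Lemma 7, and take $A$ and $\mathcal F$ from Proposition 11. Each vertex lies in at most $n^{1-c+o(1)}$ members of $\mathcal F$.

The triangles of $\mathcal F$ will typically be absent from the sample. We replace them in two stages.

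### Octahedra

We claim that whp there are pairwise edge-disjoint octahedra
$$O_{T,j}\subseteq G-X-A\qquad(T\in\mathcal F,\ j\in[m])$$
such that $O_{T,j}$ is on $T$, all near faces belong to $H_1$, and each vertex lies in $O(n^{1-c/2})$ of the octahedra.

Allocate to each pair $(T,j)$ its own $k/(6m)$ entries from the $H_1$-list of each edge of $T$. This gives $k/(6m)$ independent attempts at a triple $(x_1,x_2,x_3)$. Process the pairs in turn. Reject an attempt if the six vertices are not distinct, if one of the nine edges is not an unused edge of $G-X-A$, or if some $x_i$ has already been a new vertex at least $n^{1-c/2}$ times.

Only $o(n)$ vertices ever reach this limit, and the used edges have maximum degree $o(n)$. So an attempt is rejected with probability at most $20\alpha$. Since $(20\alpha)^{k/(6m)}\le n^{-3}$, the claim follows.

Fix $H_1$ and these octahedra. For each $T\in\mathcal F$, independently choose $O_T$ uniformly from $O_{T,1},\dots,O_{T,m}$. Call its three far faces and its opposite face *bases*.

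### Spheres

To every base we attach a sphere of the kind used by Kwan, Sah, Sawhney and Simkin [13], here of logarithmic length. Let $g$ be the least odd integer with $g\ge\log n$. Write the base as $\sigma=u_0u_ga$, with $u_0\in V_1$, $u_g\in V_2$ and $a\in V_3$.

Take new vertices $b\in V_3$ and $u_1,\dots,u_{g-1}$, with $u_j\in V_1$ for even $j$ and $u_j\in V_2$ for odd $j$. With $j$ ranging over $[g]$, put
$$F^0_\sigma=\{bu_{j-1}u_j:j\text{ odd}\}\cup\{au_{j-1}u_j:j\text{ even}\},$$
$$F^1_\sigma=\{au_{j-1}u_j:j\text{ odd}\}\cup\{bu_{j-1}u_j:j\text{ even}\}\cup\{bu_0u_g\}.$$
Then $F^0_\sigma$ decomposes a graph $\Gamma_\sigma$ disjoint from $\partial\sigma$, and $F^1_\sigma$ decomposes $\Gamma_\sigma\cup\partial\sigma$.

Embed the spheres one after another, choosing the new vertices in the order $b,u_1,\dots,u_{g-1}$. Choose each uniformly among the vertices of its class that:

- are not yet in this sphere;
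- have been a new vertex of fewer than $n^{1-c/3}$ spheres;
- are joined to its earlier neighbours, of which there are at most four, by unused edges of $G-X-A-\bigcup_TO_T$.

The union of the chosen octahedra and spheres always has maximum degree $O(gn^{1-c/3})\le n^{1-c/4}$. The second condition excludes $o(n)$ vertices. So there are always at least $n/2$ choices. Conditionally on the octahedra and all earlier spheres,
$$\text{any }r\text{ given new vertices of a sphere take prescribed values with probability at most }(2/n)^r.\tag{9}$$

Let $\Phi$ denote the random choice of all the $O_T$ and all the spheres. It is independent of $H_2$ and $H_3$.

### Completing the decomposition

For every value of $\Phi$, the graph
$$G_\Phi=G-A-\bigcup_TO_T-\bigcup_\sigma\Gamma_\sigma$$
is divisible and $2\alpha$-dense, and it contains $X$. Call $\Phi$ *good* if $H_2$ contains a packing in $G_\Phi$ whose uncovered edges form a connected graph $L\subseteq X$. By Proposition 10, each fixed $\Phi$ is good whp. By Markov's inequality, whp $H_2$ is such that $\mathbb P_\Phi(\Phi\text{ is good})\ge1/2$. Fix such an $H_2$.

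For each good $\Phi$, fix such a packing. Its uncovered graph $L$ is divisible, so we may fix a decomposition of $A\cup L$ from $\mathcal F$. Modify it as follows.

1. If $T\in\mathcal F$ is used, replace it by the near faces and the opposite face of $O_T$. Otherwise, add the far faces of $O_T$.
2. If a base $\sigma$ is now used, replace it by $F^1_\sigma$. Otherwise, add $F^0_\sigma$.

By (O), together with the packing from $H_2$ this gives a decomposition of $G$. Let $F(\Phi)$ be the set of triangles introduced in the second step. All other triangles of the decomposition belong to $H_1\cup H_2$.

It remains to show that whp $H_3$ contains $F(\Phi)$ for some good $\Phi$. By Lemma 6, it suffices to verify (1) for $\mu(\cdot)=\mathbb P_\Phi(\Phi\text{ is good},\ F(\Phi)\in\cdot)$.

### Verifying (1)

Let $P$ be a subset of some $F(\Phi)$, and let $d(v)$ denote degree in $\partial P$. Then $P$ is a packing, $d(v)\le n^{1-c/4}$, and $\sum_vd(v)=6|P|$. Put
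$$Z_\sigma=\max_{s\in\{0,1\}}(1+1/q)^{|P\cap F^s_\sigma|}.$$
The left side of (1) is at most $\mathbb E_\Phi\prod_\sigma Z_\sigma$, however the states of the spheres depend on $\Phi$.

**Claim.** *There is an absolute constant $C$ such that, conditionally on the octahedra and all earlier spheres,*
$$\mathbb EZ_\sigma\le1+C\Big(|\partial\sigma\cap\partial P|+\frac gn\sum_{v\in\sigma}d(v)+\frac{g|P|}{n^2}\Big).\tag{10}$$

*Proof.* We have
$$Z_\sigma\le1+\sum_s\ \sum_{\varnothing\ne S\subseteq F^s_\sigma}q^{-|S|}\mathbf 1[S\subseteq P].$$
Fix $s$. For $j\in[g]$, let $T_j$ be the triangle of $F^s_\sigma$ containing $u_{j-1}u_j$.

Fix a value of $b$. Consider an interval $I\subseteq[g]$ of length $l$, whose triangles involve $r$ of the vertices $u_1,\dots,u_{g-1}$. Define its *weight* as $q^{-l}(2/n)^r$ times the number of assignments to these $r$ vertices for which $T_j\in P$ for all $j\in I$. Since $P$ is a packing, such an assignment is determined by the vertex $u_j$ at either end of the interval. Recall that $q^{-1}(2/n)=1/4$.

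- If $I$ contains neither $1$ nor $g$, then $r=l+1$, and the weight is at most $4^{-l}\cdot2(d(a)+d(b))/n$.
- If $I$ contains exactly one of $1$ and $g$, then $r=l$, and the weight is at most $4^{-l}$.
- If $I=[g]$, then $r=g-1$, and the weight is at most $4^{-g}n/2\le1/2$.

If $1\in I$, the weight is zero unless $\partial P$ has an edge from $u_0$ to $\{a,b\}$. The same holds for $g\in I$ and $u_g$. Let $y(b)\le4$ be the number of edges of $\partial P$ between $\{a,b\}$ and $\{u_0,u_g\}$. The total weight of all intervals is then at most
$$\Lambda(b)=y(b)+g\,\frac{d(a)+d(b)}n\le5.$$

Split a nonempty subset of $[g]$ into its maximal intervals. These involve disjoint sets of vertices $u_j$. By (9), the expected contribution of the nonempty sets $S\subseteq\{T_1,\dots,T_g\}$ is therefore at most
$$\frac2n\sum_{b\in V_3}\big(\mathrm e^{\Lambda(b)}-1\big)\le\frac{60}n\sum_{b\in V_3}\Lambda(b).$$
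This has the form required by (10), since $\sum_by(b)\le n|\partial\sigma\cap\partial P|+d(u_0)+d(u_g)$ and $\sum_bd(b)\le6|P|$.

Finally, consider sets $S$ containing $bu_0u_g$. They contribute only if $u_0u_g\in\partial P$, and then only for one value of $b$. Their expected contribution is at most $(2/n)q^{-1}\mathrm e^5\le40$. This proves the claim. ∎

Each vertex lies in $O(n^{1-c/2})$ bases. So the last two terms in (10), summed over all bases, give $O(gn^{-c/2}|P|)=o(|P|)$.

The four bases of $O_T$ contribute at most $12$ to $\sum_\sigma|\partial\sigma\cap\partial P|$, and contribute nothing unless $O_T$ meets $\partial P$. Let $r_T$ be the number of $j$ for which $O_{T,j}$ meets $\partial P$. Since all the $O_{T,j}$ are edge-disjoint, $\sum_Tr_T\le3|P|$.

Apply (10) sphere by sphere, and then average over the independent choices of the $O_T$. We obtain
$$\mathbb E_\Phi\prod_\sigma Z_\sigma\le\mathrm e^{o(|P|)}\prod_{T\in\mathcal F}\Big(1+\frac{\mathrm e^{12C}r_T}m\Big)\le\exp\Big(\Big(\frac{3\mathrm e^{12C}}m+o(1)\Big)|P|\Big)\le\mathrm e^{\varepsilon|P|}.$$
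This verifies (1) and proves Theorem 4. ∎

## 8. The hitting time

*Proof of Theorem 1.* Let $\eta=10^{-3}$ and $k=\lceil\eta\log n\rceil$. Take $\alpha\le10^{-4}$ so small that Theorem 4 holds with this $\eta$ for $2\alpha$-dense graphs. Every edge of $G$ lies in between $0.999n$ and $n$ triangles of $G$.

For each triangle $T$ of $G$ and each $e\in\partial T$, let $e$ *propose* $T$ at the points of an independent Poisson process of rate $1/3$. A triangle *arrives* when it is first proposed. The arrival times are independent exponential variables of mean $1$, so the arrival order is uniform. Let $\tau$ be the first time at which every edge lies in a triangle that has arrived. Put
$$t_0=1.9\log n/n,\qquad t_1=3\log n/n.$$

Whp $t_0<\tau<t_1$. The upper bound follows from a union bound. For the lower bound, the expected number of edges in no triangle at time $t_0$ is $\Omega(n^{0.1})$. Two edges share at most one triangle, so their joint probability is at most $\mathrm e^{t_0}=1+o(1)$ times the product of their probabilities. Chebyshev's inequality applies.

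*Step 1: covering poor edges.* Call an edge *poor* if it makes fewer than $2k$ proposals by time $t_0$. Call it *tiny* if fewer than ten triangles containing it arrive by time $t_0$.

Even if all proposals of a given bounded set of triangles are ignored, an edge is poor with probability at most $n^{-0.6}$, and tiny with probability at most $n^{-1.8}$. For the first bound, the number of proposals is Poisson with mean $\lambda\ge0.63\log n$, and $\mathrm e^{-\lambda}(\mathrm e\lambda/2k)^{2k}\le n^{-0.6}$. For the second, the number of arrivals is binomial with mean at least $1.89\log n$.

Call distinct edges $e,e'$ *close* if there are triangles $T\supset e$ and $T'\supset e'$, possibly equal, that share an edge and arrive by $t_1$. Whp:

- **(a)** no edge is close to four poor edges;
- **(b)** no tiny edge is close to a poor edge.

Indeed, the closeness in a violation is witnessed by $r\le8$ triangles. They can be ordered so that each contains the initial edge or shares an edge with an earlier one. So there are $O(n^{2+r})$ possible witnesses, and each arrives with probability at most $t_1^r$. Ignore the proposals of the witness triangles and, for (b), of any triangle containing both edges. Poor edges stay poor and tiny edges stay tiny, and the relevant events become independent of each other and of the witness. The expected number of violations is therefore $O(n^2\log^8n\cdot n^{-2.4})=o(1)$.

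Let $\tau'$ be the first time at which every poor edge lies in a triangle that has arrived. An edge in no triangle at time $t_0$ is poor, so whp $\tau'=\tau$.

Process the poor edges in a fixed order. If the current edge $e$ is not yet covered, choose the first triangle containing it that arrives by $\tau'$ and is edge-disjoint from the earlier choices. Whp this always succeeds. If no poor edge is close to $e$, any triangle on $e$ that has arrived will do. Otherwise $e$ has at least ten such triangles by (b). By (a), at most three earlier choices interfere, and each excludes at most three of them.

Let $G'$ be $G$ minus the edges of the chosen triangles. It is divisible and has no poor edge.

*Step 2: the remaining randomness.* We expose the process in three stages.

First reveal how many proposals each edge makes in $[0,t_0]$ and in $(t_0,t_1]$. This determines the poor edges. Edges are poor independently, so whp the poor edges form a graph of maximum degree at most $\sqrt n$. Whp no edge makes more than $10\log n$ proposals by $t_1$. Given these counts, the proposed triangles are independent and uniform on their respective edges. For each edge that is not poor, mark $2k$ of its proposals in $[0,t_0]$.

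Second, reveal all proposals up to $t_1$ of triangles containing a poor edge, with their times. When $\tau'<t_1$, this determines $\tau'$ and $G'$. Each vertex lies in $O(n^{3/2})$ triangles containing a poor edge. By Chernoff's bound, whp only $O(\sqrt n\log n)$ of these are proposed, for every vertex. Hence $\Delta(G-G')=o(n)$, and $G'$ is $2\alpha$-dense.

Third, for each unrevealed marked proposal by an edge of $G'$, reveal whether it is a triangle of $G'$.

Call a marked proposal *lost* if it is revealed in the second stage or fails the test in the third. In each of these two stages, the proposals of a given edge are lost independently, with conditional probability $o(1)$. So the edge loses at least $k/2$ of them in that stage with probability at most $2^{2k}o(1)^{k/2}=n^{-\omega(1)}$.

Thus whp every edge of $G'$ retains at least $k$ marked proposals. Conditionally on everything revealed, these are independent and uniform among the triangles of $G'$ containing that edge. By Theorem 4, whp they contain a decomposition of $G'$. All of them arrive by $t_0<\tau$. Adding the triangles from Step 1 gives a decomposition of $G$ at time $\tau$. ∎

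*Proof of Corollary 2.* Couple the kept triangles with an initial segment of a uniformly random ordering. By Theorem 1, whp they contain a decomposition if and only if they cover every edge. Put $p=(\log|G|+x)/D$. For fixed $r$, any $r$ edges lie in $rD-O(1)$ triangles in total. So the $r$th factorial moment of the number of uncovered edges is
$$(1+o(1))\big(|G|(1-p)^D\big)^r\to\mathrm e^{-rx}.$$
This number therefore converges in distribution to $\mathrm{Poisson}(\mathrm e^{-x})$. ∎

*Proof of Corollary 3.* Let $k\ge(2+\varepsilon)\log n$. By Corollary 2 and monotonicity, binomial lists of density $k/n$ admit a colouring whp.

Fix all lists except one. A colouring exists exactly when the remaining list meets a certain set of colours, say of size $s$. For a uniform list of size $j$ this has probability $1-\binom{n-j}s/\binom ns$, which is concave in $j$. By Jensen's inequality, replacing a binomial list of mean size $k$ by a uniform $k$-set does not decrease the probability of success. Replace the lists one at a time.

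Now let $k\le(2-\varepsilon)\log n$. For each colour and each vertex on one side, consider the event that the colour is absent from all lists at the vertex. These $n^2$ events have probability $(1-k/n)^n\ge n^{-2+\varepsilon/2}$ and are pairwise non-positively correlated. By Chebyshev's inequality, whp one of them occurs, and then no colouring exists. ∎
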